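\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}{Conjecture}
\newcommand{\bdd}{\partial}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Knot traces and stable handle slides}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
It is shown that there are arbitrarily large families of knots with diffeomorphic $0$-traces, no two of which are related by handle slides, however many split unknots are added. The knots do become equivalent once canceling Hopf pairs are allowed. So the phenomenon that is expected to defeat the Generalized Property R Conjecture really occurs, though the examples here have surgeries other than $\#_n(S^1\times S^2)$. The obstruction is the degree of a system of equations in $SU(2)$.
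\end{abstract}

\maketitle

\section{Introductory remarks}

Gabai's Property R theorem \cite{Ga} says that only the unknot has $S^1 \times S^2$ as its $0$-framed surgery. The corresponding conjecture for links is that handle slides account for all further examples.

\begin{conj}[Generalized Property R] \label{conj:genR}
An $n$-component framed link in $S^3$ whose surgery is $\#_n(S^1\times S^2)$ can be changed by handle slides into the $0$-framed unlink.
\end{conj}

A link satisfying the hypothesis is called an \emph{R-link}. Scharlemann and Thompson \cite{ST} studied two-component R-links with a fibered component. With Gompf \cite{GST} they then found R-links, containing the square knot, that probably violate the conjecture. The reason for suspecting these links is best explained by comparing three equivalence relations.

\begin{defin}
Two framed links in $S^3$ are \emph{slide equivalent} if they differ by isotopies and handle slides. They are \emph{stably equivalent} if they become slide equivalent after a split $0$-framed unlink is added to each. They are \emph{weakly equivalent} if one may in addition introduce and remove canceling Hopf pairs, that is, canceling pairs of $1$- and $2$-handles.
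\end{defin}

The \emph{trace} of a framed link is the $4$-manifold obtained by attaching $2$-handles to $B^4$ along it. The links of \cite{GST} have the same trace as the unlink, and by work of Gompf \cite{Go} they are weakly equivalent to it. It is expected that the Hopf pair cannot be avoided, so that they are not even stably equivalent to the unlink. That expectation rests on the presumed failure of the Andrews--Curtis Conjecture \cite{AC} for certain presentations, which has not been proved. To our knowledge it has not been shown for \emph{any} two links with the same trace, R-links or not, that Hopf pairs are needed to pass between them. We show this.

\begin{thm} \label{thm:main}
For every $N \geq 1$ there are $0$-framed knots $K_0, \dots, K_N \subset S^3$ such that
\begin{enumerate}
\item their traces are all diffeomorphic, and any two of them are weakly equivalent;
\item no two of them are stably equivalent.
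\end{enumerate}
Moreover $K_0$ is a ribbon knot.
\end{thm}

Adding split unknots gives, for every $n \geq 2$, links of $n$ components that have diffeomorphic traces and are not slide equivalent. The birth or death of a canceling pair of $2$- and $3$-handles adds or deletes a split $0$-framed unknot \cite[Proposition 5.1.9]{GS}. So the theorem also says that a $4$-manifold can have two handle decompositions, each with one $0$-handle and one $2$-handle, such that every sequence of handle moves between them must create a $1$-handle.

Most progress on Conjecture \ref{conj:genR} has consisted of finding equivalences; see \cite{MSZ, MZ, Di}. The closest earlier obstruction is due to Lidman, Oliveira-Smith and Zupan \cite{LOZ}. They found links whose surgery is a connected sum of homology $S^1\times S^2$'s but which are not slide equivalent to split links. Their examples are not even weakly equivalent to split links, so they do not separate the last two relations above. Distinct knots with a common trace go back to Akbulut \cite{Ak}; see also \cite{Br, AJOT, MP}.

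Theorem \ref{thm:main} does not settle Conjecture \ref{conj:genR} or its two-component case. The proof uses a quotient of the fundamental group of the surgered manifold in a way that gives no information when that group is free. This is made precise in Section \ref{sect:R}.

All manifolds are smooth and oriented.

\section{Handle slides and Andrews--Curtis moves}

\begin{defin}
An \emph{Andrews--Curtis move} on a tuple $(w_0, \dots, w_k)$ of elements of a group replaces one entry $w_i$ by $w_i^{-1}$, by a conjugate of $w_i$, or by $w_iw_j$ for some $j \neq i$. Tuples related by a sequence of such moves are \emph{AC-equivalent}.
\end{defin}

By composing moves one can permute the entries, or multiply an entry by any element of the normal closure of the others. Homomorphisms carry AC-equivalent tuples to AC-equivalent tuples. Throughout, $F_k$ is the free group on $z_1, \dots, z_k$, and $(w, \mathbf z)$ abbreviates $(w, z_1, \dots, z_k)$.

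Surgery on a framed link $L$ produces a manifold containing a dual link, formed by the cores of the surgery tori. Its components are freely homotopic to the meridians of $L$, and they normally generate the fundamental group. When one component of $L$ slides over another, the surgered manifold is unchanged and the dual link also changes by a handle slide \cite[Lemma 2.1]{ST}. So the AC-equivalence class of the tuple of meridians is a slide invariant. For stabilized knots this takes the following form.

\begin{lemma} \label{lemma:AC}
Let $K$ and $K'$ be nontrivial $0$-framed knots. Let $\pi, \pi'$ be the fundamental groups of their surgeries, and let $\mu \in \pi$, $\mu' \in \pi'$ be their meridians. If $K$ and $K'$ are stably equivalent, then for some $k$ and some isomorphism $\phi: \pi \to \pi'$ the tuples $(\phi(\mu), \mathbf z)$ and $(\mu', \mathbf z)$ are AC-equivalent in $\pi' * F_k$.
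\end{lemma}

\begin{proof}
Slides preserve the number of components, so the same number $k$ of unknots is added to each knot. By the preceding remarks there is an isomorphism $\Phi: \pi * F_k \to \pi' * F_k$ for which $(\Phi(\mu), \Phi(z_1), \dots, \Phi(z_k))$ is AC-equivalent to $(\mu', \mathbf z)$.

Zero-framed surgery on a nontrivial knot is irreducible \cite{Ga}, so $\pi$ and $\pi'$ are freely indecomposable and not cyclic. By the Kurosh subgroup theorem, applied to $\Phi$ and to $\Phi^{-1}$, the subgroup $\Phi(\pi)$ is conjugate to $\pi'$. After composing with an inner automorphism we may assume $\Phi(\pi) = \pi'$. Let $\phi$ be the restriction of $\Phi$ to $\pi$.

The element $\phi(\mu)$ normally generates $\pi'$. Hence Andrews--Curtis moves replace each $\Phi(z_i)$ by its image under the retraction $\pi' * F_k \to F_k$. These images form a basis of $F_k$, because $\Phi$ induces an isomorphism between the quotients by the normal closures of $\pi$ and $\pi'$. Nielsen moves change this basis to $z_1, \dots, z_k$.
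\end{proof}

The difficulty lies in telling AC-equivalence classes apart. Finite quotients are of no help, since for $k \geq 1$ they see only the abelianization \cite{BLM}. We will use a continuous family of representations instead.

\section{A degree that survives stabilization}

Counting solutions of group equations in a compact Lie group by a degree is an idea of Gerstenhaber and Rothaus \cite{GR}. Boyer \cite{Bo} and Howie \cite{Ho} let generators of finite order range over their conjugacy classes, in order to show that certain elements do not normally generate a free product. Here the elements do normally generate, so there are no solutions on the conjugacy class. We count the solutions in a ball that it bounds.

Regard $SU(2)$ as the group $S^3$ of unit quaternions, and set
$$\Delta = \{ q \in S^3 : \re q \geq -\tfrac12 \}.$$
This is a $3$-ball, and $\bdd \Delta$ is the set of elements of order $3$. Cubing maps $(\Delta, \bdd \Delta)$ to $(S^3, 1)$ with degree $2$. Indeed, if $q = \cos t + s \sin t$ with $s$ a unit imaginary quaternion, then each of the regions $0 < t < \pi/3$ and $\pi/3 < t < 2\pi/3$ is mapped onto $S^3 - \{\pm 1\}$ by an orientation-preserving diffeomorphism.

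Fix a finite group $A$ and a homomorphism $\sigma: A \to S^3$. Put
$$\Gamma = \langle x \mid x^3 \rangle * A, \qquad G_k = \Gamma * F_k, \qquad \widetilde G_k = \langle x \rangle * A * F_k,$$
where $\langle x \rangle$ is infinite cyclic. Thus $G_k$ is the quotient of $\widetilde G_k$ by the normal closure of $x^3$.

Let $B = \Delta \times (S^3)^k$. A point of $B$ assigns values to $x, z_1, \dots, z_k$, and together with $\sigma$ it determines a homomorphism $\widetilde G_k \to S^3$. So each element of $\widetilde G_k$ defines a map $B \to S^3$, and each tuple $w = (w_0, \dots, w_k)$ defines a map
$$w: B \to (S^3)^{k+1}.$$
Suppose that the image of $w$ normally generates $G_k$. At a point of $\bdd B$ the homomorphism factors through $G_k$ and is nontrivial on $x$, so it cannot kill every $w_i$. Hence $w(\bdd B)$ misses $\mathbf 1 = (1, \dots, 1)$, and $w$ has a well-defined degree $\deg w$ over $\mathbf 1$. Let $\det w$ be the determinant of the matrix of exponent sums of $x, z_1, \dots, z_k$ in $w_0, \dots, w_k$. Define
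$$\Theta_\sigma(w) = 3 \deg w - 2 \det w.$$

\begin{prop} \label{prop:theta}
The integer $\Theta_\sigma(w)$ depends only on the image of $w$ in $G_k$. An Andrews--Curtis move changes it at most by a sign.
\end{prop}

\begin{proof}
For the first claim it suffices to compare $w$ with the tuple $w'$ in which one entry $w_i$ is replaced by $w_i u x^3 u^{-1}$, where $u \in \widetilde G_k$. Let $c$ be the cofactor of the entry of the exponent matrix that records the exponent of $x$ in $w_i$. Then $\det w' - \det w = 3c$.

The maps $w$ and $w'$ agree on $\bdd B$. They therefore combine to give a map $f = (f_0, \dots, f_k)$ on the double
$$DB = (\Delta \cup_\bdd \Delta) \times (S^3)^k,$$
equal to $w'$ on the positively oriented half and to $w$ on the other. Its degree is $\deg w' - \deg w$.

Let $\omega$ be the orientation class in $H^3(S^3)$. Let $\xi, \zeta_1, \dots, \zeta_k \in H^3(DB)$ be the orientation classes of the factors. When two maps to $S^3$ are multiplied pointwise, their pullbacks of $\omega$ add. Consider the folding map $DB \to B$ followed by a single letter. For $z_l$ this pulls $\omega$ back to $\zeta_l$. For $x$ the pullback is zero because $\Delta$ is contractible, and for a letter of $A$ it is zero because the map is constant. The map equal to $x^3$ on the positive half and to $1$ on the other pulls $\omega$ back to $2\xi$. So, writing $e_{jl}$ for the exponent sum of $z_l$ in $w_j$,
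$$f_j^* \omega = 2 \delta_{ij}\, \xi + \sum_{l=1}^k e_{jl}\, \zeta_l.$$
The cup product of these $k+1$ classes of odd degree is $2c \, \xi \zeta_1 \cdots \zeta_k$. Thus $\deg w' - \deg w = 2c$, and $\Theta_\sigma(w') = \Theta_\sigma(w)$.

For the second claim, note that every move in $G_k$ lifts to a move in $\widetilde G_k$. The degree of $w$ is the intersection number of its graph with $B \times \{\mathbf 1\}$ in $B \times (S^3)^{k+1}$. Each move changes the graph by a diffeomorphism of this product that covers the identity of $B$ and fixes $B \times \{\mathbf 1\}$. Multiplying one entry by another, or conjugating an entry by a function on $B$, preserves the orientation of the fibers and does not change $\det w$. Inverting an entry reverses the orientation of the fibers and changes the sign of $\det w$.
\end{proof}

So $|\Theta_\sigma|$ is an invariant of AC-equivalence classes of normally generating $(k+1)$-tuples in $G_k$. It is easy to compute on the tuples that we need.

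\begin{lemma} \label{lemma:compute}
Suppose $g = u x^{\epsilon} u^{-1} \cdot v a v^{-1}$ normally generates $\Gamma$, where $u, v \in \Gamma$, $\epsilon = \pm 1$, and $a \in A$ has order prime to $3$. Then for every $k$,
$$|\Theta_\sigma(g, \mathbf z)| = \begin{cases} 1 & \text{if } \re \sigma(a) > -\frac12, \\ 2 & \text{if } \re \sigma(a) < -\frac12. \end{cases}$$
\end{lemma}

\begin{proof}
Lift $u$ and $v$ to $\langle x \rangle * A$. The map defined by $(g, \mathbf z)$ is the product of $g: \Delta \to S^3$ with the identity of $(S^3)^k$, so we may assume $k = 0$. Then $\det g = \epsilon$.

Since $\Delta$ is contractible, the maps $u, v: \Delta \to S^3$ can be deformed to the constant map $1$. No solution of $g = 1$ appears on $\bdd \Delta$ during the deformation, because an element of order $3$ is not conjugate to $\sigma(a)^{-1}$. Hence $\deg g$ is the degree over $1$ of the map $q \mapsto q^\epsilon \sigma(a)$ on $\Delta$. This is $\epsilon$ if $\sigma(a) \in \Delta$ and $0$ otherwise. So $\Theta_\sigma$ is $\epsilon$ in the first case and $-2\epsilon$ in the second.
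\end{proof}

We now choose $A$. Let $I \subset S^3$ be the binary icosahedral group. It is perfect, and it is normally generated by any noncentral element. Choose $b \in I$ of order $4$, and choose $c \in I$ of order $5$ with $\re c = \cos(4\pi/5) < -\frac12$. Put $A = I^N$, and for $0 \leq j \leq N$ put
$$a_j = (\underbrace{c, \dots, c}_{j}, \underbrace{b, \dots, b}_{N-j}) \in A, \qquad g_j = x a_j \in \Gamma.$$

\begin{prop} \label{prop:elements}
Each $g_j$ normally generates $\Gamma$, and all the $g_j$ have the same image in $H_1(\Gamma)$. If $\alpha$ is an automorphism of $\Gamma$, and $(\alpha(g_i), \mathbf z)$ is AC-equivalent to $(g_j, \mathbf z)$ in $\Gamma * F_k$ for some $k$, then $i = j$.
\end{prop}

\begin{proof}
The order of $a_j$ divides $20$, so killing $x a_j$ kills both $x$ and $a_j$. The commutators of $a_j$ with any one factor of $A$ normally generate that factor, so all of $A$ dies too. Since $A$ is perfect, $H_1(\Gamma) = \Z/3$ and each $g_j$ has the same image as $x$.

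For $a \in A$, let $\nu(a)$ be the number of conjugacy classes of homomorphisms $\sigma: A \to S^3$ with $\re \sigma(a) < -\frac12$. This is finite, and it is unchanged when an automorphism of $A$ is applied to $a$.

We claim that the numbers $\nu(a_j)$ are distinct. The image of a factor $I$ under $\sigma$ is trivial or nonabelian, and a nonabelian subgroup of $S^3$ has centralizer $\{\pm 1\}$. So a nontrivial $\sigma$ factors through exactly one projection $A \to I$. A homomorphism $I \to S^3$ cannot send $b$ to $-1$, because $b$ normally generates a perfect group. It therefore sends $b$ to an element of real part $0$ or $1$. It follows that $\nu(a_j) = j\,\nu(a_1)$. Finally $\nu(a_1) > 0$, as the first projection followed by the inclusion $I \subset S^3$ shows.

A finite subgroup of $\Gamma$ is conjugate into one of the two free factors. So $\alpha(A)$ is conjugate to $A$. Also $\alpha(x)$ is conjugate to $x^{\pm 1}$, since it is nonzero in $H_1(\Gamma)$. Thus
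$$\alpha(g_i) = u x^{\pm 1} u^{-1} \cdot v \beta(a_i) v^{-1}$$
for some $u, v \in \Gamma$ and some automorphism $\beta$ of $A$. By Proposition \ref{prop:theta} and Lemma \ref{lemma:compute}, for every $\sigma$ we have $\re \sigma(\beta(a_i)) < -\frac12$ if and only if $\re \sigma(a_j) < -\frac12$. Hence $\nu(a_i) = \nu(\beta(a_i)) = \nu(a_j)$, and $i = j$.
\end{proof}

\section{Knots with a common trace}

It remains to find the elements $g_j$ as meridians of knots that share a trace. Nothing special about $\Gamma$ is needed for this.

\begin{thm} \label{thm:realize}
Let $\Gamma$ be a finitely presented group that is not cyclic. Suppose that each of $g_0, \dots, g_N$ normally generates $\Gamma$, and that they all have the same image in $H_1(\Gamma)$. Then there are a $4$-manifold $W$ with boundary $Y$, an epimorphism $\rho: \pi_1(Y) \to \Gamma$, and weakly equivalent $0$-framed knots $K_0, \dots, K_N$, with $K_0$ ribbon, such that
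\begin{enumerate}
\item $W$ is the trace of each $K_j$;
\item $\rho$ takes the meridian of $K_j$ to a conjugate of $g_j$;
\item every automorphism of $\pi_1(Y)$ preserves the kernel of $\rho$.
\end{enumerate}
\end{thm}

The common trace will come from a handle diagram whose $1$-handles can be canceled in several ways. For one $1$-handle this is the mechanism of dualizable patterns and of the construction of Piccirillo \cite{Br, MP, Pi}. The homomorphism will come from banding together the components of a trivial link, as in Johnson's proof \cite{Jo} of Gonz\'alez-Acu\~na's theorem \cite{GA} on quotients of knot groups.

Let $M = \#_N(S^1 \times S^2)$ be the boundary of $\natural_N(S^1 \times B^3)$. Let $S_i = \{pt\} \times S^2$, in the $i$-th summand, be the belt sphere of the $i$-th $1$-handle.

\begin{defin} \label{def:chain}
A framed link $C = C_0 \cup \dots \cup C_N \subset M$ is a \emph{chain} if it has the following two properties.
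\begin{enumerate}
\item[(a)] For $1 \leq i \leq N$, the curve $C_{i-1}$ meets $S_i$ transversally in one point and misses $S_l$ for all $l > i$.
\item[(b)] For each $j$ with $0 \leq j < N$ there is an ambient isotopy, supported away from $S_1 \cup \dots \cup S_j$, after which each $C_i$ with $i > j$ meets $S_i$ transversally in one point and misses $S_l$ for all $l < i$.
\end{enumerate}
\end{defin}

Given a chain, let $W$ be obtained by attaching $2$-handles to $\natural_N(S^1 \times B^3)$ along $C$. Let $Y = \bdd W$, and let $\mu_j \in \pi_1(Y)$ be a meridian of $C_j$.

\begin{lemma} \label{lemma:cancel}
For each $j$, the $2$-handles other than $C_j$ cancel the $1$-handles. So $C_j$ becomes a framed knot $K_j \subset S^3$ with trace $W$ and meridian $\mu_j$. The knots $K_j$ are weakly equivalent to each other.
\end{lemma}

\begin{proof}
If $j < N$, perform the isotopy in (b). Consider the pairs
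$$(C_N, S_N), \dots, (C_{j+1}, S_{j+1}), \ (C_0, S_1), \dots, (C_{j-1}, S_j)$$
in this order. Each curve meets its own sphere once and misses all the later spheres in the list. Slide the other curves over the first curve until they miss the first sphere, and cancel that pair. This creates no intersections with the later spheres, so we may continue down the list. Every $K_j$ is thus obtained from the same diagram by isotopies, slides and cancellations of Hopf pairs.
\end{proof}

\begin{lemma} \label{lemma:color}
There are a chain and an epimorphism $\rho: \pi_1(Y) \to \Gamma$ such that each $\rho(\mu_j)$ is conjugate to $g_j$ and each $K_j$ is $0$-framed.
\end{lemma}

\begin{proof}
We start with a trivial link whose meridians are labeled by elements of $\Gamma$.

Fix $i$ with $1 \leq i \leq N$. The elements $h^{-1}h'$, with $h$ and $h'$ conjugate to $g_i$, generate a normal subgroup of $\Gamma$ with cyclic quotient. This subgroup contains $[\Gamma, \Gamma]$, and hence contains $g_i^{-1} g_{i-1}$. So we can write
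\begin{equation} \label{eq:sphere}
g_{i-1} = h_0 h_1^{-1} h_2 \cdots h_{2m-1}^{-1} h_{2m},
\end{equation}
where each $h_l$ is conjugate to $g_i$. (The number $m$ and the $h_l$ depend on $i$.)

Choose $2m+2$ points in order along an arc in $S^2$. Their products with $S^1$ are parallel curves $P_i, Q_{i,0}, \dots, Q_{i,2m}$ in the $i$-th summand of $M$. Orient them alternately and give them the product framing. Their complement in $S^1 \times S^2$ is the product of $S^1$ with a punctured sphere. By \eqref{eq:sphere}, its fundamental group has a homomorphism to $\Gamma$ that kills the $S^1$ factor and sends the oriented meridians to $g_{i-1}, h_0, \dots, h_{2m}$. Let $R_i$ be the annulus, a product of $S^1$ with a subarc, that runs from $Q_{i,0}$ to $Q_{i,2m}$.

Next choose finitely many conjugates of $g_0$ that generate $\Gamma$. Use them to label the meridians of an oriented $0$-framed unlink $O_1 \cup \dots \cup O_r$, placed in a ball that misses the spheres $S_i$ and everything chosen so far. Let $L$ be the union of all the curves. The fundamental group of $M - L$ is a free product, and the labels define an epimorphism $\rho_0: \pi_1(M - L) \to \Gamma$ that kills every framed longitude.

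Now choose disjoint bands, compatible with the orientations and missing the spheres $S_i$, as follows:
\begin{itemize}
\item from $Q_{i,l-1}$ to $Q_{i,l}$ for each $i$ and $l$, lying in $R_i$;
\item from $Q_{i,2m}$ to $P_{i+1}$ for each $i < N$;
\item from $P_1$ to each $O_s$.
\end{itemize}
Bands of the last two kinds are to meet the annuli $R_i$ only at their ends. The bands fuse $L$ into $N+1$ curves. The curve $C_0$ is made from $P_1$ and the $O_s$. For $i \geq 1$, the curve $C_i$ is made from the $Q_{i,l}$ and, if $i<N$, from $P_{i+1}$.

Compare the meridians at the two ends of a band by transporting one of them along its core. Their images under $\rho_0$ are conjugate, and we want them to be equal. Pushing a finger of the band across $O_s$ changes the class of the core by a conjugate of a meridian of $O_s$ or its inverse. The labels of the $O_s$ generate $\Gamma$, and $M - \bigcup S_i$ is connected. So finitely many such finger moves, along disjoint arcs that miss the spheres, make the two images equal for every band. Let $C$ be the result of fusing $L$ along the altered bands. Frame it by the corresponding band sums of the framed longitudes of $L$.

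The link $C$ is a chain. Property (a) holds because the bands miss the spheres. For (b), first undo the finger moves on the bands of the curves $C_i$ with $i > j$. Those moves crossed only $C_0$, so they can be undone by an ambient isotopy that drags $C_0$ along and is supported away from all the spheres. The fusion of $Q_{i,0}, \dots, Q_{i,2m}$ is then an embedded curve in $R_i$ that generates $H_1(R_i)$. Straighten it to a core circle by an isotopy supported near $R_i$, keeping fixed the band to $P_{i+1}$. Now $C_i$ meets $S_i$ once and misses the earlier spheres.

Let $E$ be the exterior of the union of $L$ and the bands. The exterior of $C$ is obtained from $E$ by attaching one $2$-handle for each band. The attaching curve runs along one face of the band and back along the other, and it imposes the relation that the meridians at the two ends are equal. So the composition $\pi_1(E) \to \pi_1(M-L) \to \Gamma$ factors through $\pi_1(M - C)$. A framed longitude of $C$ lies in $E$, and in $\pi_1(M-L)$ it is a product of conjugates of framed longitudes of $L$. It therefore maps trivially, and we obtain the epimorphism $\rho: \pi_1(Y) \to \Gamma$.

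The same argument applies to the same link with $\Z$ in place of $\Gamma$ and every label equal to the generator $1$. So $H_1(Y)$ is infinite, and the framing of each $K_j$ is zero.
\end{proof}

To obtain the remaining properties we alter $C_0$ by a satellite operation. Let $D \subset M$ be a disk that misses the spheres $S_i$ and the curves $C_1, \dots, C_N$, and meets $C_0$ transversally in its interior. Let $J$ be a knot with exterior $E(J)$. Remove a neighborhood of $\bdd D$ and glue in $E(J)$, matching the meridian of $J$ to the longitude of $\bdd D$ and the longitude of $J$ to the meridian of $\bdd D$. A ball around $D$ remains a ball. So $M$ is unchanged, and the effect on $C$ is to tie the strands of $C_0$ that pass through $D$ into the knot $J$. Call this \emph{tying $J$ along $D$}. It has the following properties.

\begin{itemize}
\item The new link is again a chain, since only $C_0$ has changed, and only away from the spheres.
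\item The new boundary $Y^+$ is obtained from $Y$ by replacing a solid torus with $E(J)$. Abelianizing $\pi_1(E(J))$ gives an epimorphism $\pi_1(Y^+) \to \pi_1(Y)$ that preserves the $\mu_j$ and is an isomorphism on first homology. So the conclusions of Lemma \ref{lemma:color} persist.
\item If $K_0$ and $J$ are ribbon knots, then so is the new $K_0$. Indeed, $J$ is a fusion of an unlink, and parallel copies of its bands exhibit the new knot as a fusion of the old one with a split unlink.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:realize}]
Begin with the chain of Lemma \ref{lemma:color}. Tie the reversed mirror image of $K_0$ along a meridian disk of $C_0$. This replaces $K_0$ by the ribbon knot $K_0 \# -K_0$. Keep the same notation for the new chain. By Lemma \ref{lemma:cancel}, only property (3) remains to be arranged.

Let $\Omega = M - (C \cup S_1 \cup \dots \cup S_N)$. We claim that $\pi_1(\Omega) \to \pi_1(Y)$ is onto. The group $\pi_1(M - C)$ is generated by $\pi_1(\Omega)$ together with loops $t_1, \dots, t_N$, where $t_i$ crosses $S_i$ once and misses the other spheres. By (a), the framed longitude of $C_{i-1}$ is a word in $\pi_1(\Omega)$ and $t_1, \dots, t_i$ in which $t_i$ appears exactly once. This longitude is trivial in $Y$, so the claim follows by induction on $i$.

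Since $\mu_0$ normally generates $\pi_1(Y)$, every element of $\pi_1(Y)$ is a product of conjugates of $\mu_0^{\pm 1}$ by loops in $\Omega$. Every element is therefore represented by the boundary of a disk $D$ of the kind above: join a small disk to meridian disks of $C_0$ by thin bands that follow these loops. As $\Gamma$ is finitely presented, $\ker \rho$ is normally generated by finitely many nontrivial elements. Represent them by the boundaries $\eta_1, \dots, \eta_p$ of disjoint such disks $D_1, \dots, D_p$. (If the kernel is trivial there is nothing to prove.)

Let $Z$ be the exterior of $\eta_1 \cup \dots \cup \eta_p$ in $Y$. The knot $K_0$ is nontrivial because $\Gamma$ is not cyclic, so $Y$ is irreducible \cite{Ga}. No $\eta_s$ lies in a ball, so $Z$ is irreducible. Since $\pi_1(Y)$ is not cyclic, $Z$ is not a solid torus, and hence $\bdd Z$ is incompressible. There are infinitely many hyperbolic ribbon knots, for example among the two-bridge knots. Choose one, $J$, whose exterior is not homeomorphic to any piece of the JSJ decomposition of $Z$. Tie $J$ along each $D_s$.

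The new $K_0$ is ribbon, and the new boundary $Y^+$ is the union of $Z$ with $p$ copies of $E(J)$. The quotient of $\pi_1(Y^+)$ by the normal closure of the fundamental groups of these copies is
$$\pi_1(Y) / \langle\!\langle \eta_1, \dots, \eta_p \rangle\!\rangle = \Gamma.$$
So that normal closure is exactly the kernel of the new epimorphism $\pi_1(Y^+) \to \Gamma$.

The manifold $Y^+$ is Haken. Its JSJ pieces are those of $Z$ together with the $p$ copies of $E(J)$. By Waldhausen's theorem \cite{Wa}, any automorphism of $\pi_1(Y^+)$ is induced, up to conjugation, by a homeomorphism. By the uniqueness of the JSJ decomposition \cite{JS, Joh}, the homeomorphism can be isotoped to permute the pieces. By the choice of $J$ it then permutes the copies of $E(J)$, and so the automorphism preserves the kernel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:realize} to the group $\Gamma = \Z/3 * I^N$ and the elements $g_0, \dots, g_N$ of Proposition \ref{prop:elements}. The resulting knots are nontrivial and weakly equivalent, they have a common trace, and $K_0$ is ribbon.

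Suppose $K_i$ and $K_j$ are stably equivalent. By Lemma \ref{lemma:AC} there is an automorphism $\phi$ of $\pi_1(Y)$ such that $(\phi(\mu_i), \mathbf z)$ and $(\mu_j, \mathbf z)$ are AC-equivalent in $\pi_1(Y) * F_k$. By property (3), $\rho \phi = \alpha \rho$ for some automorphism $\alpha$ of $\Gamma$. Applying $\rho * \mathrm{id}$, we find that $(\alpha(g_i), \mathbf z)$ and $(g_j, \mathbf z)$ are AC-equivalent in $\Gamma * F_k$. Proposition \ref{prop:elements} gives $i = j$.
\end{proof}

\section{Could these knots give counterexamples to Generalized Property R?} \label{sect:R}

Because $K_0$ is ribbon, all the knots of Theorem \ref{thm:main} occur in R-links, and these R-links resemble the ones in \cite{GST}.

\begin{cor} \label{cor:R}
Each $K_j$ is a component of an R-link $L_j$ that has the same trace as an unlink and is weakly equivalent to it.
\end{cor}

\begin{proof}
Write $K_0$ as a fusion of an unlink $U_0 \cup \dots \cup U_r$, and let $V$ consist of $0$-framed parallel copies of $U_1, \dots, U_r$. Then $L_0 = K_0 \cup V$ is obtained from the unlink $U_0 \cup V$ by sliding $U_0$ over the components of $V$. Regard $V$ as a framed link in $Y$, and carry it along the moves that take $K_0$ to $K_j$. The result is a link $L_j$ that contains $K_j$, is weakly equivalent to $L_0$, and has the same trace.
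\end{proof}

By Theorem \ref{thm:main}, the step that replaces $K_0$ by $K_j$ cannot be carried out with slides and split unknots alone. But $L_j$ might be simplified in some other way, by sliding $K_j$ over the remaining components. The invariant $\Theta_\sigma$ cannot rule this out, for this or any other R-link. The reason is that the meridians of an R-link normally generate a free group.

\begin{prop}
Let $y = (y_0, \dots, y_k)$ be a basis of a free group $F$, and let $r = (r_0, \dots, r_k)$ normally generate $F$. Let $\psi: F \to G_k$ be a homomorphism whose image normally generates $G_k$. Then $\Theta_\sigma(\psi(r)) = \pm \Theta_\sigma(\psi(y))$.
\end{prop}

\begin{proof}
Lift $\psi$ to $\widetilde G_k$. The map defined by $\psi(r)$ is the map defined by $\psi(y)$, followed by the word map $r: (S^3)^{k+1} \to (S^3)^{k+1}$. Since $r$ normally generates $F$, the only preimage of $\mathbf 1$ under the word map is $\mathbf 1$. Its local degree there is the determinant $\pm 1$ of the exponent matrix of $r$. So both $\deg$ and $\det$ are multiplied by this same sign.
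\end{proof}

\bigskip

{\bf Afterword:} We do not know whether the links $L_j$ are stably equivalent to unlinks. The knots $K_j$ come in finite families and are built by satellite operations. It would be interesting to know whether a single trace can carry infinitely many stable classes, and whether Hopf pairs are ever needed to pass between fibered knots, the setting of \cite{ST}.

\end{document}
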